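\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\def\pf{\noindent{\bf Proof.\quad}}
\def\endpf{\hfill$\blacksquare$\medskip}

\begin{document}
\title{Global weak solutions for wave maps\\ into non-homogeneous targets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct global weak solutions of the wave map equation on $\R^{1+d}$, $d\ge3$, for arbitrary initial data of finite energy. The target may be any closed manifold of negative curvature, any closed surface whose finite covers carry no Killing field, or any closed manifold with a generic metric. The solutions are strongly continuous in the energy space. They satisfy the energy inequality outside an arbitrarily short initial layer, in which the excess is arbitrarily small. For the same targets, every smooth map which is constant outside a compact set is a weak limit of weak wave maps.
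\end{abstract}

\section{Introduction}

Let $N$ be a closed connected Riemannian manifold of dimension $n\ge2$, isometrically embedded in a Euclidean space. Let $\pi$ be the nearest point projection onto $N$. We study the Cauchy problem
\begin{equation}\label{wm}
\left\{
\begin{array}{l}
P(u):=\Box u-d^2\pi(u)(\p^\mu u,\p_\mu u)=0,\\
(u,u_t)|_{t=0}=(u_0,u_1),
\end{array}\right.
\end{equation}
for $u:[0,\infty)\times\R^d\to N$, $d\ge3$. Here $\Box=\p^\mu\p_\mu=\p_t^2-\Delta$. We write $\p u=(u_t,\nabla u)$ and call $P(u)$ the \emph{force} of $u$. Smooth solutions conserve the energy
\[
E(u(t))=\frac12\int_{\R^d}|\p u(t,x)|^2\,dx .
\]
The data have \emph{finite energy} $E_0$ if $u_0\in N$ and $u_1\in T_{u_0}N$ a.e., and $\nabla u_0,u_1\in L^2$. A \emph{weak solution} is an $N$-valued map with $\p u\in L^\infty_{loc}(L^2)$ and $P(u)=0$ in distributions.

\subsection{Variational wave systems after singularities}

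System \eqref{wm} is the Euler--Lagrange equation of $\iint|u_t|^2-|\nabla u|^2$. For $N=S^2$ it is the director equation of a nematic liquid crystal with equal elastic constants. For a torus with a conformally flat metric it describes an inhomogeneous elastic medium whose inertia and stiffness are proportional.

Variational wave systems form singularities in finite time. See Shatah \cite{S} and \cite{CST} for wave maps, Glassey, Hunter and Zheng \cite{GHZ} for liquid crystals, and Chen, Huang and Liu \cite{CHL} for inhomogeneous elasticity. At the singularities in \cite{CHL} the energy density becomes infinite while the energy stays locally bounded. One therefore asks whether the evolution can be continued in the energy class. For the variational wave equation in one space dimension, this was answered by Bressan and Zheng \cite{BZ}.

For \eqref{wm}, global weak solutions were obtained by Shatah \cite{S} when $N$ is a sphere, and by Freire \cite{F} when $N$ is a compact homogeneous space. Both proofs use Killing fields to write the equation in divergence form. When $d=2$, M\"uller and Struwe \cite{MS} treated all closed targets by means of the compactness theorem of \cite{FMS}. When $d\ge3$, existence for general targets has remained open; see the recent account of Geng and Wang \cite{GW}.

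Let $K(\sigma)$ be the sectional curvature of a $2$-plane $\sigma$, and define the Lipschitz function
\[
\kappa(y)=\max\{|K(\sigma)|:\ \sigma\subset T_yN\}.
\]
We assume that $N$ satisfies at least one of the following conditions.
\begin{itemize}
\item[{\bf (A)}] $N$ has negative sectional curvature.
\item[{\bf (B)}] $n=2$, and no finite cover of $N$ has a nonzero Killing field.
\item[{\bf (C)}] $\kappa$ is smooth near some point, at which the functions $\varphi_1=\kappa$, $\varphi_{j+1}=\langle\nabla\kappa,\nabla\varphi_j\rangle$ satisfy $d\varphi_1\wedge\dots\wedge d\varphi_n\ne0$.
\end{itemize}

\begin{theorem}\label{main}
Let $d\ge3$ and let $N$ satisfy {\rm(A)}, {\rm(B)} or {\rm(C)}. For all data of finite energy $E_0$ and every $\e>0$, problem \eqref{wm} has a global weak solution with $u-u_0,\ \p u\in C([0,\infty);L^2(\R^d))$ and
\begin{equation}\label{enineq}
E(u(t))\le E_0+\e\quad\text{for } t\ge0,\qquad E(u(t))\le E_0\quad\text{for } t\ge\e .
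\end{equation}
\end{theorem}

\begin{remark}
Some comments on Theorem \ref{main} are in order.
\begin{itemize}
\item[(1).] On every closed manifold, {\rm(C)} holds for an open and dense set of smooth metrics (Lemma \ref{generic}). Condition {\rm(B)} holds for every metric on a surface of negative Euler characteristic, and for triaxial ellipsoids. Condition {\rm(A)} includes all closed hyperbolic manifolds.
\item[(2).] No smallness, symmetry or continuity of the data is assumed. Thus any classical solution of finite energy can be continued past its blowup time, by applying the theorem to its weak limit at that time.
\item[(3).] We do not obtain $E(u(t))\le E_0$ for $0<t<\e$, and we claim neither uniqueness nor partial regularity. Targets with some symmetry, such as surfaces of revolution, are not covered.
\end{itemize}
\end{remark}

\subsection{Weak limits of wave maps}

The existence results quoted above rest on weak continuity of the equation. For our targets, weak continuity fails completely.

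\begin{theorem}\label{main2}
Let $d$ and $N$ be as in Theorem \ref{main}. Let $v:\R^{1+d}\to N$ be smooth and constant outside a ball $\Omega$. Then there are weak solutions $u_k$ on $\R^{1+d}$, equal to $v$ outside $\Omega$, with $\p u_k$ bounded in $C(\R;L^2)$ and
\[
\sup_t\big(\|u_k(t)-v(t)\|_{L^1}+\|\p u_k(t)-\p v(t)\|_{L^1}\big)\to0 .
\]
\end{theorem}

\begin{remark}
In particular, there are nonconstant weak wave maps which are constant outside a compact subset of space-time. Theorem \ref{main2} is false if $N$ has a Killing field $Y\neq0$, because the law $\p^\mu\langle Y(u),\p_\mu u\rangle=0$ passes to weak limits.
\end{remark}

\subsection{Energy concentration and cancellation of forces}

A small friction which controls $\|u_t\|_{L^\infty}$ prevents concentration of energy. It yields global maps whose force has small total mass. We then cancel this force by creating concentrations on purpose. A static concentration moves a force along a geodesic of $N$ without changing its length. To shorten it we use concentrations which oscillate in time: a trapped mode if the curvature is negative, and otherwise two counter-propagating beams which confine each other. The part of the force that cannot be cancelled is measured by a function on $TN$. This function is convex on the fibres and invariant under the geodesic flow, and each of (A), (B), (C) makes it vanish.

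The iteration is a form of convex integration \cite{MSv,DS}. The initial excess of energy has a counterpart in Wiedemann's theorem for the Euler equations \cite{W}. For non-uniqueness for semilinear wave equations see \cite{QZ}. Irregular harmonic maps were built by repeated insertion of concentrations by Rivi\`ere \cite{R}, and the size of our concentrations is the critical one of Cioranescu and Murat \cite{CM}.

\bigskip
Section 2 provides the approximate solutions. In Section 3 we insert concentrations into a rough map. Section 4 contains the two oscillating constructions. In Section 5 we prove Theorems \ref{main} and \ref{main2}.

\section{Global maps with a small force}

For an open interval $I$, let $\mathcal C(I)$ be the class of maps $u:I\times\R^d\to N$ with $\p u\in C(I;L^2)$ and $P(u)\in C(I;L^1)$. For $y\in N$, let $\Pi(y)=d\pi(y)$ be the projection onto $T_yN$.

Suppose that $U$ is bounded, $\p U\in L^2_{loc}$ and $\Box U\in L^1_{loc}$. If $\Psi$ is a smooth $N$-valued function near the closure of the range of $U$, then
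\begin{equation}\label{chain}
P(\Psi(U))=d\Psi(U)\Box U+B_\Psi(U)(\p^\mu U,\p_\mu U),
\end{equation}
with $B_\Psi$ smooth. Note that $B_\pi(y)$ vanishes on tangent vectors. In particular $P(u)\in T_uN$ a.e.\ for $u\in\mathcal C(I)$.

We write $\|f\|$ for the total mass of a measure. A family of measures $f(t)$ is \emph{tight} if $|f(t)|(\{|x|>R\})\to0$ as $R\to\infty$, uniformly in $t$.

\begin{lemma}[Friction]\label{friction}
Given data of finite energy, there is a continuous nondecreasing function $\delta_0:[0,\infty)\to[0,1]$, vanishing exactly at $0$, with the following property. Let $\delta=\delta_0$, or let $\delta$ be a constant in $(0,1]$. Then there is an $N$-valued map $u$ with these data such that
\[
\p u\in C([0,\infty);L^2),\qquad u_t\in L^1_{loc}([0,\infty);L^\infty),
\]
and $P(u)(t)$ is a tight family of measures with $\|P(u)(t)\|\le\delta(t)$. The energy is nonincreasing, and $E(u(t))=E_0$ only if $u_t=0$ on $(0,t)$.
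\end{lemma}

\pf
\emph{Step 1: approximation.} Choose $0=R_0<R_1<\dots\to\infty$ so that, for $k\ge2$, the data have energy at most $16^{-k}$ in $\{|x|>R_{k-1}-k\}$. Set
\begin{gather*}
A_k=\{R_{k-1}\le|x|<R_k\},\qquad \tn\phi=\sum_{k\ge1}2^{-k}\|\phi\|_{L^\infty(A_k)},\\
\mathcal B=\{g\in L^2:\|g\|_{L^1(A_k)}\le2^{-k}\text{ for all }k\}.
\end{gather*}
The $L^2$-projection $\mathsf p$ onto the closed convex set $\mathcal B$ is Lipschitz and acts separately on each $A_k$. It satisfies $\mathsf p(v)\cdot v\ge0$ a.e. Its variational inequality gives
\begin{equation}\label{proj}
\langle \mathsf p(v/\varrho),v\rangle_{L^2}\ge\langle g,v\rangle_{L^2}-\tfrac\varrho4\|g\|_{L^2}^2\qquad(g\in\mathcal B,\ \varrho>0),
\end{equation}
and the same holds on each $A_k$.

Let $V\ge0$ be a smooth function of the distance to $N$, which vanishes exactly on $N$ and is constant outside a tubular neighbourhood. Penalizing as in \cite{S}, we solve
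\begin{equation}\label{pen}
\Box u^\varrho+\varrho^{-1}\nabla V(u^\varrho)=-\delta(t)\,\mathsf p(u^\varrho_t/\varrho)
\end{equation}
with the given data. The nonlinear terms are globally Lipschitz in $L^2$, so there is a global solution, and
\[
E(u^\varrho(t))+\varrho^{-1}\int V(u^\varrho(t))+\int_0^t\!\!\int\delta\,\mathsf p(u_t^\varrho/\varrho)\cdot u^\varrho_t=E_0 .
\]
By the energy inequality outside a light cone, the dissipation in $[0,k]\times A_k$ is at most $16^{-k}$ for $k\ge2$.

Along a sequence $\varrho\to0$ we have $u^\varrho\to u\in N$ a.e., and $\p u^\varrho\rightharpoonup\p u$. Put
\[
S_k(t)=2^{-k}\int_0^t\delta\,\|u_t\|_{L^\infty(A_k)},\qquad D(t)=E_0-\sum_kS_k(t)-E(u(t)).
\]
By \eqref{proj}, $S_k(t)$ is at most the lower limit of the dissipation in $[0,t]\times A_k$. Hence $S_k(k)\le16^{-k}$ for $k\ge2$, and $D\ge0$ a.e. Moreover,
\begin{equation}\label{defect}
\limsup_{\varrho\to0}\int\zeta(t)\|\p u^\varrho-\p u\|_{L^2}^2\,dt\le2\int\zeta D\,dt\qquad(0\le\zeta\in C_c).
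\end{equation}

\emph{Step 2: the limit equation.} Let $Z(U)=\chi(U)\Pi(\pi U)$, where $0\le\chi\le1$ is a cutoff equal to $1$ near $N$. Then $Z\nabla V=0$, and $Z$ has operator norm at most $1$. From \eqref{pen},
\[
\p^\mu\big(Z(u^\varrho)\p_\mu u^\varrho\big)-\big(dZ(u^\varrho)\p^\mu u^\varrho\big)\p_\mu u^\varrho=-\delta Z(u^\varrho)\,\mathsf p(u^\varrho_t/\varrho).
\]
Thus $Z(u^\varrho)u^\varrho_t$ is equicontinuous in time in the weak topology of $L^2$, and so is $\nabla u^\varrho$. It follows that $\p u$ is weakly continuous, that $u$ takes the data, and that $D\ge0$ for all $t$. Expanding the quadratic term around $\p u$ and using \eqref{defect}, we get
\begin{equation}\label{limit}
|\langle P(u),\phi\rangle|\le\int\big(\delta\,\tn\phi+CD\|\phi\|_{L^\infty}\big)\,dt,\qquad\phi\in C^1_c((0,\infty);H^1\cap L^\infty).
\end{equation}

\emph{Step 3: choice of $\delta_0$.} The equicontinuity above is uniform over all continuous functions $\delta\le1$. By weak lower semicontinuity there is a nondecreasing function $\omega$, independent of $\delta$, with $\omega(0+)=0$ and $E_0-E(u(t))\le\omega(t)$. Choose $\delta_0\ge\min(1,\sqrt\omega)$.

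Since $S_k\le\omega$, for $\delta=\delta_0$ we obtain
\[
\int_0^t\|u_t\|_{L^\infty(A_k)}=2^k\int_0^t\frac{dS_k}{\delta}\le2^k\big(S_k(t)+2\sqrt{S_k(t)}\big).
\]
For constant $\delta$ the left side equals $2^kS_k(t)/\delta$. In both cases the sum over $k$ converges. So $M(t)=\|u_t(t)\|_{L^\infty}$ belongs to $L^1_{loc}[0,\infty)$.

\emph{Step 4: $D=0$.} Let $J,J'$ be mollifications in time. Then $Ju_t(t)\in H^1\cap L^\infty$, and
\[
\frac d{dt}\int\p Ju\cdot\p J'u=\langle J\Box u,J'u_t\rangle+\langle J'\Box u,Ju_t\rangle .
\]
Write $\Box u=P(u)+A$, where $A\in L^\infty(L^1)$ is normal to $N$. Integrate over $[s,t]\subset(0,\infty)$, and let first $J'$ and then $J$ tend to the identity.

By weak continuity the left side tends to $2E(u(t))-2E(u(s))$. The terms with $A$ tend to $2\iint A\cdot u_t=0$; to see this, move the mollifiers off $u_t$ and use $M\in L^1$. Estimating the remaining terms by \eqref{limit}, we find
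\[
E(u(s))-E(u(t))\le\int_s^t\big(\delta\,\tn{u_t}+CDM\big).
\]
This means $D(t)\le D(s)+C\int_s^tDM$. Since $D(s)\le\omega(s)\to0$ as $s\to0$, Gronwall's inequality gives $D=0$. Hence the energy is continuous, and $\p u$ is strongly continuous. The other claims follow from $D=0$ and \eqref{limit}.
\endpf

Smooth maps need not be dense among $N$-valued maps of finite energy. We therefore regularize only the force.

\begin{lemma}\label{smooth}
Let $u$ be $N$-valued with $\p u\in C(I;L^2)$ and $u_t\in L^1_{loc}(I;L^\infty)$. Suppose that $f=P(u)$ is tight and $\|f(t)\|\le h(t)$, where $h>0$ is continuous. For every continuous $\eta>0$ on $I$ there is $\bar u\in\mathcal C(I)$ with
\[
\|\bar u-u\|_{L^2}+\|\p(\bar u-u)\|_{L^2}\le\eta(t),\qquad\|P(\bar u)\|_{L^1}\le C(N)\,h(t)\qquad(t\in I).
\]
\end{lemma}

\pf
We begin with a linear statement. Let $v$ have compact support in space-time, with $v\in C(L^\infty)$ and $\p v\in C(L^2)$. Suppose that $\Box v=g+b$, where $\|g(t)\|\le a$ and $b\in C(L^1)$. We claim that for each $\eta_0>0$ there is $\tilde v$, supported in an arbitrarily small neighbourhood of ${\rm supp}\,v$, with $\p\tilde v\in C(L^2)$, $\Box\tilde v\in C(L^1)$ and
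\begin{equation}\label{lin}
\|\tilde v-v\|_{L^\infty}+\|\p(\tilde v-v)\|_{L^2}\le\eta_0,\qquad\|\Box\tilde v-b\|_{L^1}\le a+\eta_0\qquad\text{for all }t.
\end{equation}

After mollifying in time we may assume that $v,g,b$ are smooth in $t$. Each $\p_t^jg(t)$ is then a finite measure in $L^1+H^{-1}$. Such a measure vanishes on sets of zero Newtonian capacity \cite{BGO}. Hence so does $\nu=\int|\p_t^4g(t)|\,dt$, and we have $g(t)=\vartheta(t)\nu$ with $\vartheta\in C^2(\R;L^\infty(\nu))$.

Let $\mathcal N$ be the Newtonian kernel. The potential $\mathcal N*\nu$ is finite outside a set of zero capacity, hence $\nu$-a.e. By Egorov's theorem, $\nu$ is carried by disjoint compact sets $E_i$ on each of which
\[
\int_{|x-x'|<r}\mathcal N(x-x')\,d\nu(x')\to0\quad\text{uniformly in $x$ as }r\to0 .
\]
For $\nu_i=\nu|_{E_i}$ the convergence is uniform on all of $\R^d$. Indeed, a point $\bar x\in E_i$ nearest to $x$ satisfies $|\bar x-x'|\le2|x-x'|$ for all $x'\in E_i$.

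Let $j_r$ be a radial mollifier in $x$. Then $0\le\mathcal N-j_r*\mathcal N\le\mathcal N\,1_{\{|x|<r\}}$. So for suitable $r_i$, the function
\[
z(t)=\sum_i(j_{r_i}*\mathcal N-\mathcal N)*(\vartheta(t)\nu_i)
\]
is as small as we wish in $C^2(\R;L^\infty)$, and is supported near ${\rm supp}\,v$. The inequality $\|\nabla z\|^2_{L^2}\le\|z\|_{L^\infty}\|\Delta z\|$ shows that $\nabla z$ is small and continuous in $L^2$. Finally,
\[
\Box(v+z)=b+z_{tt}+\sum_ij_{r_i}*(\vartheta\nu_i).
\]
The last sum lies in $C(L^1)$ and has norm at most $a$. This proves \eqref{lin}.

Now take a locally finite partition of unity $\zeta_k$ on $I\times\R^d$ with compact supports, and let $a_k=\sup_t\|\zeta_kf(t)\|$. We partition first in $t$, into short intervals, and then in $x$, into a large ball and widely spaced annuli. By tightness we can arrange that, for each $t$, the sum of the $a_k$ over those $\zeta_k$ which are active near $t$ is at most $Ch(t)$.

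We have $\Box(\zeta_ku)=\zeta_kf+b_k$, where $b_k\in C(L^1)$ and $\sum b_k=A=d^2\pi(u)(\p^\mu u,\p_\mu u)$. Apply \eqref{lin} to each $\zeta_ku$, with rapidly decreasing tolerances, and add the results. The sum $U$ is as close to $u$ as we wish, uniformly and in energy, and $\|\Box U-A\|_{L^1}\le Ch$. Since $d\pi(u)A=0$ and $B_\pi(u)(\p^\mu u,\p_\mu u)=0$, formula \eqref{chain} shows that $\bar u=\pi(U)$ has the required properties.
\endpf

\section{Insertion of concentrations}

A bounded open set $\Omega\subset\R^{1+d}$ is \emph{tame} if each time slice of $\p\Omega$ has measure zero. By compactness, the slices of the $r$-neighbourhood of $\p\Omega$ then have uniformly small measure as $r\to0$. Ellipsoids are tame. We write $\Omega_t$ for the slice of $\Omega$ at time $t$.

We shall cut $\Omega$ by a fine cubical grid, none of whose faces is contained in a time slice. The pieces are tame. Any function in $C(I;L^1)$ can be approximated in $L^1(\Omega_t)$, uniformly in $t$, by \emph{step functions}, that is, functions which are constant on the pieces.

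A \emph{weight} is a function $m(y,F)\ge0$ on $TN$ which is positively $1$-homogeneous in $F$ and Lipschitz on $\{|F|\le1\}$. For non-tangent $F$ we put $m(y,F)=m(y,\Pi(y)F)$. A weight is \emph{admissible} if there is a constant $C_m$ with the following property.

\begin{itemize}
\item[{\bf (R)}] For all $u\in\mathcal C(I)$, all tame $\Omega\Subset I\times\R^d$ and all $\eta>0$, there is $\tilde u\in\mathcal C(I)$, equal to $u$ outside a compact subset of $\Omega$, such that for every $t$
\begin{gather}
\|\tilde u-u\|_{L^1}+\|\p(\tilde u-u)\|_{L^1}\le\eta,\qquad
\|\p(\tilde u-u)\|^2_{L^2}\le C_m\int_{\Omega_t}|P(u)|+\eta,\label{R1}\\
\int_{\Omega_t}|P(\tilde u)|\le\int_{\Omega_t}m(u,P(u))+\eta .\label{R2}
\end{gather}
\end{itemize}
The weight $|F|$ is admissible. Our aim is to show that $|F|/2$ is admissible. Let $m_*$ be the pointwise infimum of all admissible weights.

\begin{lemma}\label{min}
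The minimum of two admissible weights is admissible. Consequently $m_*$ is upper semicontinuous and is the decreasing limit of a sequence of admissible weights. If $m_*\equiv0$, then $|F|/2$ is admissible.
\end{lemma}

\pf
Approximate $(m_1-m_2)(u,P(u))$ by a step function. Apply (R) for $m_1$ on the pieces where the step function is negative, and for $m_2$ on the others. This proves the first claim. The second follows from Lindel\"of's theorem, and the third from Dini's theorem on the unit tangent bundle.
\endpf

A \emph{block} at $y\in N$ with \emph{charge} $\Phi\in T_yN$ is a map $W=\exp_yw$, where $w:\R\times\R^3\to T_yN$ is smooth and periodic in $t$, and for large $|x|$
\[
w=G(x)\Phi,\qquad\Delta G=0,\qquad G(x)=\frac1{4\pi|x|}+O(|x|^{-2}).
\]
A geodesic composed with a harmonic function has no force, so $P(W)=0$ for large $|x|$. If $T$ is the period, we set
\[
\mathcal I_W(m)=\frac1T\int_0^T\!\!\int_{\R^3}m(W,P(W))\,dx\,dt .
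\]

\begin{lemma}[Insertion]\label{insert}
Let $W$ be a block at $y$ with charge $\Phi$, and let $F\in T_yN$. If $m$ is admissible, or if $m=m_*$, then
\begin{equation}\label{star}
m_*(y,F)\le m(y,F-\Phi)+\mathcal I_W(m).
\end{equation}
\end{lemma}

\pf
By Lemma \ref{min} we may take $m$ admissible. We may also assume $F\ne0$. It suffices to show that, for some constant $C$, the weight
\[
m'(y',F')=m(y',F'-\beta\Phi)+\beta\big(\mathcal I_W(m)+C|y'-y|\big),\qquad\beta=|F'|/|F|,
\]
is admissible. Let $f=P(u)$, and approximate $|f|/|F|$ by a positive step function $b$. We work on one piece of $\Omega$, so that $b$ is constant.

\emph{Step 1: a lattice of blocks.} Let $G_0$ be a $\mathbb Z^3$-periodic solution of $-\Delta G_0=\sum_{k\in\mathbb Z^3}\delta_k-1$. Let $\chi\in C_c^\infty(B_{1/2})$ equal $1$ on $B_{1/4}$. Fix a large integer $l$. For small $L$ put $r=bL^3$. On the cube of side $L$ centred at $Lk$, with $\xi=(x_1,x_2,x_3)-Lk$, define
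\[
w^r=w\Big(\frac tr+\frac{Tk_1}l,\frac\xi r\Big),\qquad
w_L=\chi\Big(\frac\xi L\Big)\Big(w^r-\frac{r\Phi}{4\pi|\xi|}\Big)+\frac rLG_0\Big(\frac\xi L\Big)\Phi .
\]
Then $w_L$ is smooth on $\R^{1+d}$ and independent of $x_4,\dots,x_d$. It satisfies
\begin{equation}\label{wL}
w_L-w^r=O(L^2),\qquad\p(w_L-w^r)=O(L),\qquad\Box w_L=\Box w^r-b\Phi+O(L^2).
\end{equation}
We have $|w^r|\le Cr(r+|\xi|)^{-1}$ and $|\p w^r|\le Cr(r+|\xi|)^{-2}$. With $W^r=\exp_yw^r$, both $\Box w^r$ and $P(W^r)$ are $O(r^{-2})$ and are supported in the \emph{cores} $|\xi|\le Cr$.

It follows that $w_L$ is bounded, and that $w_L$ and $\p w_L$ tend to zero in $L^1_{loc}$, uniformly in $t$. Also
\[
|\Box w_L|+|\p w_L|^2\le C\nu_L,\qquad\nu_L:=b+r^2(r+|\xi|)^{-4}.
\]
The mean value $\bar\nu_L$ of $\nu_L$ is at most $Cb$. The constants $C$ here do not depend on $b$.

On each cube, $\|\nu_L-b\|_{L^{6/5}}\le Cr^{1/2}$. The Sobolev--Poincar\'e inequality on cubes then gives $|\int g(\nu_L-\bar\nu_L)|\le C_b\|\nabla g\|_{L^2}$ for $g$ supported in a fixed ball. For smooth $g$ this integral tends to zero. Therefore
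\begin{equation}\label{cap}
\int g\,(\nu_L-\bar\nu_L)\,dx\to0\quad\text{uniformly for such $g$ in compact subsets of }H^1 .
\end{equation}

\emph{Step 2: the new force.} Let $0\le\theta\le1$ be smooth, compactly supported in our piece, and equal to $1$ outside a thin neighbourhood of its boundary. Put
\[
\hat u=\Psi(u,\theta w_L),\qquad\Psi(u,w)=\exp_u(\Pi(u)w).
\]
By \eqref{chain}, $\hat u\in\mathcal C(I)$. Below, $o(1)$ denotes terms which tend to zero in $L^1$ as $L\to0$, uniformly in $t$.

The families $|\p u(t)|^2$ and $|f(t)|$ are uniformly integrable. Hence $|\theta w_L|(|\p u|^2+|f|)$ and $|\p u||\p(\theta w_L)|$ are $o(1)$. Since $\Psi(u,0)=u$, formula \eqref{chain} gives
\[
P(\hat u)=f+\theta\,\Psi_w(u,\theta w_L)\Box w_L+\theta^2B(u,\theta w_L)(\p^\mu w_L,\p_\mu w_L)+o(1),
\]
where $B$ is the $ww$-part of $B_\Psi$. Where $\theta\ne1$, this is bounded by $|f|+C\nu_L+o(1)$. The integral of this bound over the thin neighbourhood is uniformly small. Where $\theta=1$, we replace $u$ by $y$ in the coefficients and use \eqref{wL}:
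\[
P(\hat u)=f-b\Phi+P(W^r)+O(|u-y|\nu_L)+o(1).
\]

The cores have vanishing measure, and on them $|\hat u-W^r|\le C|u-y|+O(L^2)$. Elsewhere $P(W^r)=0$ and $|\hat u-u|\le C|w_L|$. Because of the phase shifts, the mean of $m(W^r,P(W^r))$ over $l$ consecutive cubes is $b$ times a Riemann sum for $\mathcal I_W(m)$, at every time. We apply \eqref{cap} to $g=\theta|u-y|$ and sum over the pieces. This gives, for all $t$,
\begin{equation}\label{mid}
\int_{\Omega_t}m(\hat u,P(\hat u))\le\int_{\Omega_t}m'(u,f)+\eta ,
\end{equation}
provided that we choose $b$, $l$, $\theta$ and $L$ suitably, in this order.

The same estimates give $\int_{\Omega_t}|P(\hat u)|\le C\int_{\Omega_t}|f|+\eta$. They also give \eqref{R1} for $\hat u$, because
\[
|\p(\hat u-u)|\le C|\theta w_L||\p u|+C|\p(\theta w_L)|.
\]
Finally, apply (R) for $m$ to $\hat u$. By \eqref{mid}, the resulting map verifies (R) for $m'$.
\endpf

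Let $\mathcal G_s$ be the geodesic flow on $TN$, and let $X$ be its generator.

\begin{lemma}[Transport]\label{transport}
The function $m_*(y,\cdot)$ is sublinear and $1$-Lipschitz. For $s\ge0$ we have $m_*\le m_*\circ\mathcal G_s$, with equality a.e. In particular $Xm_*=0$ in distributions. If $m_*\le c|F|$ a.e., then $m_*\le c|F|$ everywhere.
\end{lemma}

\pf
Let $\rho$ be a smooth radial probability density on $\R^3$, supported in a thin shell around $|x|=1/(4\pi s)$. Its Newtonian potential $G$ is close to $s$ on this shell. With $\gamma(\tau)=\exp_y(\tau\Phi)$, the block $W=\gamma(G)$ has charge $\Phi$ and force $\rho\,\gamma'(G)$. Letting the shell shrink in \eqref{star}, we obtain
\[
m_*(y,F+\Phi)\le m(y,F)+m(\mathcal G_s(y,\Phi))
\]
for admissible $m$ and $s>0$. By continuity this holds for $s=0$ as well. Let $m$ decrease to $m_*$. Then $s=0$ gives sublinearity, and $F=0$ gives monotonicity. The Lipschitz bound follows from $m_*\le|F|$. Equality a.e.\ holds because $\mathcal G_s$ preserves the Liouville measure on $\{|F|\le1\}$.

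If $m_*\le c|F|$ a.e., then the inequality holds on the whole fibre over almost every point. For any $y$ and a.e.\ small $F$, the point $\exp_yF$ is one of these points. Monotonicity, homogeneity and continuity in $F$ finish the proof.
\endpf

\section{Two oscillating blocks}

Our convention is $K(\sigma)=\langle R(e_1,e_2)e_2,e_1\rangle$ for an orthonormal basis $e_1,e_2$ of $\sigma$.

\begin{lemma}[A trapped mode]\label{trap}
Under {\rm(A)} there is a block $W$, with charge $\Phi$, such that $\mathcal I_W(|F|)<|\Phi|$.
\end{lemma}

\pf
Fix a unit speed geodesic $\gamma$ and Fermi coordinates $(s,z)\in\R\times\R^{n-1}$ along it. Then
\[
g_{ss}=1-\mathcal R(s)(z,z)+O(|z|^3),\qquad g_{si}=O(|z|^2),\qquad g_{ij}=\delta_{ij}+O(|z|^2),
\]
where $\mathcal R(s)(z,z)=\langle R(z,\gamma')\gamma',z\rangle\le-a|z|^2$ for some $a>0$. On $L^2(\R^3;\R^{n-1})$ consider
\[
H_\tau=-\Delta-|x|^2\,\mathcal R\big(\tau-\tfrac12|x|^2\big),\qquad\tau\in\R .
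\]
The potential is comparable to $|x|^2$, and its $\tau$-derivative is $O(|x|^2)$. So the lowest eigenvalue $\lambda(\tau)$ is Lipschitz and lies between two positive constants. Hence there is $\tau$ at which $\lambda'(\tau)$ exists and is less than $a$.

For a normalized eigenfunction $\phi$, the variational characterization of $\lambda$ gives $\lambda'(\tau)=-\int|x|^2\mathcal R'(\phi,\phi)$. Therefore
\begin{equation}\label{Q}
\mathcal Q(\phi):=\int\Big(\tfrac13|(H_\tau-\lambda)\phi|^2+3\mathcal R(\phi,\phi)-|x|^2\mathcal R'(\phi,\phi)\Big)\,dx<-2a .
\end{equation}
Cutting off at a large radius, we obtain $\phi\in C^\infty_c$ with $\mathcal Q(\phi)<0$.

Let $\rho\ge0$ be smooth, radial, compactly supported, and equal to $3$ on a ball containing ${\rm supp}\,\phi$. Let $s(x)$ be its Newtonian potential plus a constant, chosen so that $s=\tau-\frac12|x|^2$ on this ball. For small $\alpha$, let $W$ have the Fermi coordinates $(s(x),z)$, where $z=\alpha\phi(x)\cos(\sqrt\lambda\,t)$. The exponential map of the universal cover is a diffeomorphism. So $W$ is a block at $\gamma(s(\infty))$, with $|\Phi|=\int\rho$.

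The covariant components of the force are $P_k=\p^\mu(g_{kj}\p_\mu W^j)-\frac12\p_kg(\p^\mu W,\p_\mu W)$. Thus
\begin{align*}
P_s&=\rho+{\rm div}\big(\mathcal R(z,z)\nabla s\big)-\tfrac12\mathcal R'(z,z)|\nabla s|^2+O(\alpha^3),\\
P_z&=\Box z-|\nabla s|^2\mathcal Rz+O(\alpha^2).
\end{align*}
Outside ${\rm supp}\,\phi$ we have $|P(W)|=\rho$. On ${\rm supp}\,\phi$, where $\rho=3$,
\[
|P(W)|=P_s+\tfrac32\mathcal R(z,z)+\tfrac16|P_z|^2+O(\alpha^3).
\]
Hence $\mathcal I_W(|F|)=|\Phi|+\frac14\alpha^2\mathcal Q(\phi)+O(\alpha^3)$, which is less than $|\Phi|$ for small $\alpha$.
\endpf

The next lemma holds for every closed target.

\begin{lemma}[Self-trapped beams]\label{beam}
We have $\langle\nabla\kappa(y),\nabla_Fm_*(y,F)\rangle=0$ a.e.\ on $TN$.
\end{lemma}

\pf
Fix a point $y$ at which $\kappa$ is differentiable and positive. Let $\sigma={\rm span}(e_1,e_2)$ maximize $|K|$ at $y$, and write $K=K(\sigma)$. Since $\sigma$ is a critical plane,
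\begin{equation}\label{crit}
R(e_1,e_2)e_2=Ke_1,\qquad R(e_1,e_2)e_1=-Ke_2 .
\end{equation}
Put $S(Z;X_1,X_2,X_3,X_4)=\langle(\nabla_ZR)(X_1,X_2)X_3,X_4\rangle$ and $k(e)=S(e;e_1,e_2,e_2,e_1)$. Comparing $\kappa$ with the curvature of the parallel translates of $\sigma$, we find
\[
k(e)/K=\langle\nabla\kappa,e\rangle/\kappa .
\]

\emph{Step 1: two averages.} In normal coordinates $w\in T_yN$,
\[
g(Y,Z)=\langle Y,Z\rangle-\tfrac13\langle R(Y,w)w,Z\rangle+g_3(w)(Y,Z)+O(|w|^4),
\]
where $g_3(w)(Y,Z)=-\frac16S(w;Y,w,w,Z)$. The Christoffel form is $\Gamma=\Gamma_1+\Gamma_2+O(|w|^3)$, with $\Gamma_j$ of degree $j$ in $w$:
\begin{align*}
\Gamma_1(w)(Y,Z)&=\tfrac13\big(R(w,Y)Z+R(w,Z)Y\big),\\
2\langle\Gamma_2(w)(Y,Z),e\rangle&=\p_Yg_3(Z,e)+\p_Zg_3(Y,e)-\p_eg_3(Y,Z).
\end{align*}
On the torus of angles $(\theta_1,\theta_2)$ set
\[
a=e_1\cos\theta_1+e_2\sin\theta_1,\qquad b=e_1\cos\theta_2+e_2\sin\theta_2,\qquad v=a+b .
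\]
The average of $a\otimes a'$, and that of $b\otimes b'$, is $\frac12(e_1\otimes e_2-e_2\otimes e_1)$.

By the first Bianchi identity and \eqref{crit}, the $\theta_1$-average of $\Gamma_1(a)(a',b')$ is $\frac12R(e_1,e_2)b'=\frac K2b$. Likewise, the $\theta_2$-average of $\Gamma_1(b)(a',b')$ is $\frac K2a$. All the other Fourier modes of $\Gamma_1(v)(a',b')$ have two nonzero indices. So there is a trigonometric polynomial $z$ with
\begin{equation}\label{z}
\p_{\theta_1}\p_{\theta_2}z+\Gamma_1(v)(a',b')=\tfrac K2v .
\end{equation}

Next consider $\langle\Gamma_2(v)(a',b'),e\rangle$. Its first two terms are derivatives in $\theta_1$ and $\theta_2$. So its mean over the torus is the mean of
\[
\tfrac1{12}\big[S(e;a',v,v,b')+S(v;a',e,v,b')+S(v;a',v,e,b')\big].
\]
Only the terms in which one $v$ is replaced by $a$ and the other by $b$ contribute.
\begin{itemize}
\item The means of $S(e;a',a,b,b')$ and $S(e;a',b,a,b')$ are $k(e)$ and $\frac12k(e)$.
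\item The second Bianchi identity gives $S(e_1;e_2,e,e_1,e_2)-S(e_2;e_1,e,e_1,e_2)=k(e)$. Hence the means of $S(a;a',e,b,b')$ and $S(b;a',e,a,b')$ are $\frac12k(e)$ and $\frac14k(e)$.
\item By symmetry, the third term has the same mean as the second.
\end{itemize}
The total is $\frac1{12}(\frac32+\frac34+\frac34)k(e)=\frac14k(e)$. With $p=-2/K$, we conclude that
\begin{equation}\label{mean}
q(\theta_1,\theta_2):=p\,\Gamma_2(v)(a',b')\quad\text{has mean value}\quad-\frac{\nabla\kappa}{2\kappa}.
\end{equation}

\emph{Step 2: the block.} Write $x=(x_1,x')\in\R\times\R^2$. The equation $-\Delta Q+Q=Q^3$ on $\R^2$ has a smooth positive radial solution $Q(x')$, which is $O(e^{-|x'|/2})$ together with its derivatives \cite{We}.

For small $\alpha$ put $\ell=\alpha^{-3}$. Let $0\le\chi\le1$ be a cutoff with uniformly bounded derivatives, equal to $1$ on the cylinder $\{|x_1|,|x'|\le\ell\}$ and supported in its unit neighbourhood. Let $G$ be the Newtonian potential of $\chi Q^4$. Then $|G|\le C\log\ell$ and $|\nabla G|\le C$. Define
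\[
\theta_1=\omega t+\lambda x_1,\qquad\theta_2={\rm sgn}(p)(\omega t-\lambda x_1),
\]
where $\lambda^2-\omega^2=1$ and $2(\lambda^2+\omega^2)=|p|\alpha^{-2}$. On functions of $(\theta_1,\theta_2,x')$ we then have
\begin{equation}\label{box}
\Box=p\alpha^{-2}\p_{\theta_1}\p_{\theta_2}-\p_{\theta_1}^2-\p_{\theta_2}^2-\Delta_{x'},
\end{equation}
and the form $\Gamma(\p^\mu w,\p_\mu w)$ splits in the same way. Given $\Phi\in T_yN$, let $W=\exp_yw$ with
\[
w=\alpha^2G\Phi+\chi\big[\alpha Qv+\alpha^3Q^3z-\alpha^4GQ^2\,\Gamma_1(\Phi)(a,b)\big].
\]
This is a block with charge $\alpha^2\big(\int\chi Q^4\big)\Phi$.

Its force in coordinates is $\Box w+\Gamma(w)(\p^\mu w,\p_\mu w)$. Note that $\lambda=O(\alpha^{-1})$ and $\Gamma(s\Phi)(\Phi,\Phi)=0$. On the cylinder, \eqref{box} gives
\begin{align*}
\Box w&=\alpha Q^3\big(v+p\,\p_{\theta_1}\p_{\theta_2}z\big)+\alpha^2Q^4\Phi-p\alpha^2GQ^2\Gamma_1(\Phi)(a',b')+\dots,\\
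\Gamma(w)(\p^\mu w,\p_\mu w)&=p\alpha Q^3\Gamma_1(v)(a',b')+\alpha^2Q^4q+p\alpha^2GQ^2\Gamma_1(\Phi)(a',b')+\dots,
\end{align*}
where the omitted terms are $O(\alpha^3e^{-|x'|/2}\log\ell)$. The terms of order $\alpha$ cancel, by \eqref{z} and $pK=-2$. Hence
\[
P(W)=\alpha^2Q^4(\Phi+q)+O(\alpha^3e^{-|x'|/2}\log\ell)
\]
on the cylinder. On the rest of ${\rm supp}\,\chi$ the force is $O(e^{-|x'|/2})$, so its integral there is $O(1)=o(\alpha^2\ell)$. Elsewhere the force vanishes.

\emph{Step 3: conclusion.} Apply \eqref{star} with $F$ equal to the charge and $m$ admissible. Divide by $\alpha^2\int\chi Q^4$ and let $\alpha\to0$. Averaging in $(t,x_1)$ becomes averaging over the torus. Letting $m$ decrease to $m_*$ and using homogeneity, we obtain
\[
m_*(y,\Phi)\le\frac1{4\pi^2}\iint m_*\big(y,\Phi+sq(\theta_1,\theta_2)\big)\,d\theta_1d\theta_2\qquad\text{for all }\Phi\text{ and all }s>0 .
\]
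Let $s\to0$. By \eqref{mean}, $\langle\nabla\kappa,\nabla_Fm_*\rangle\le0$ wherever $m_*(y,\cdot)$ is differentiable. Since $\nabla\kappa=0$ a.e.\ on $\{\kappa=0\}$, this inequality holds a.e.\ on $TN$. On the other hand, integration by parts in $F$ and $Xm_*=0$ give
\[
\int_{TN}\langle\nabla\kappa,\nabla_Fm_*\rangle\,e^{-|F|^2/2}=\int_{TN}m_*\,X\big(\kappa\,e^{-|F|^2/2}\big)=0 .
\]
So the integrand on the left vanishes a.e.
\endpf

\section{Removal of the force: proof of Theorems \ref{main} and \ref{main2}}

\begin{lemma}\label{zero}
Under {\rm(A)}, {\rm(B)} or {\rm(C)}, the weight $|F|/2$ is admissible.
\end{lemma}

\pf
By Lemmas \ref{min} and \ref{transport}, it suffices to prove that $m_*=0$ a.e.

\emph{Case} (A). The geodesic flow is ergodic on the unit tangent bundle \cite{A}, so $m_*=c|F|$ a.e. By upper semicontinuity and Lemma \ref{transport}, this holds everywhere. For the block of Lemma \ref{trap}, \eqref{star} gives $c|\Phi|\le c\,\mathcal I_W(|F|)$. Hence $c=0$.

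\emph{Case} (C). For a vector field $Y$ on $N$, let $V_Y=\langle Y,\nabla_F\rangle$. A computation in coordinates gives the identity
\[
[V_Y,[X,V_Z]]=V_{\nabla_YZ+\nabla_ZY},
\]
which is familiar in the control of mechanical systems \cite{LM}. For $Y=\nabla\kappa$ and $Z=\nabla\varphi_j$, the right side is $V_{\nabla\varphi_{j+1}}$.

Let $O$ be a small neighbourhood of the point in (C). By Lemmas \ref{transport} and \ref{beam} and induction, $V_{\nabla\varphi_j}m_*=0$ in distributions on $TO$, for all $j$. Thus $\nabla_Fm_*=0$ there, and $m_*=0$ a.e.\ on $TO$.

By invariance, $m_*=0$ a.e.\ on $\mathcal U=\bigcup_{s\in\R}\mathcal G_s(TO)$. Every fibre of $\mathcal U$ is nonempty, open, and symmetric under $F\mapsto-F$. A nonnegative sublinear function which vanishes on such a set vanishes identically. So $m_*=0$ a.e.

\emph{Case} (B). If the curvature is constant, then it is negative, and case (A) applies. Otherwise, let $\Sigma$ be a nonempty regular level set of $K$ on which $K\ne0$. Let $O$ be a neighbourhood of $\Sigma$ on which $K\ne0$ and $dK\ne0$. The function
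\[
\bar m(y,F)=m_*(y,F)+m_*(y,-F)
\]
is a seminorm in $F$, and it is a.e.\ invariant under $\mathcal G_s$.

By Lemma \ref{beam}, $\bar m(y,\nabla\kappa)=0$ for a.e.\ $y\in O$. A degenerate seminorm on a plane is the modulus of a linear form. So $\bar m^2=\mathcal T(F,F)$ a.e.\ on $TO$, for a bounded symmetric tensor $\mathcal T$. Invariance means that the symmetrized covariant derivative of $\mathcal T$ vanishes. This system has injective symbol, so $\mathcal T$ is smooth.

Consequently, on $\mathcal U=\bigcup_s\mathcal G_s(TO)$, the function $\bar m$ agrees a.e.\ with a continuous invariant function. The latter vanishes along all geodesics normal to $\Sigma$. Every point of $N$ lies on such a geodesic, so $\bar m(y,\cdot)$ is degenerate for a.e.\ $y\in N$. As before, $\bar m^2=\mathcal T(F,F)$ a.e.\ on $TN$, where $\mathcal T$ is smooth and has rank at most one.

Suppose that $\mathcal T\not\equiv0$. Where $\mathcal T\ne0$ we have $\mathcal T=Y\otimes Y$, with $Y$ a Killing field defined up to sign. Pass to an oriented cover, on which Killing fields are holomorphic. The square $Y^2$ is a continuous section of $(T^{1,0})^{\otimes2}$ which is holomorphic off its zero set. By Rad\'o's theorem it is holomorphic everywhere.

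The pair $(Y,\nabla Y)$ solves a linear ODE along curves. So $|Y|+|\nabla Y|$ stays between positive constants along a ray which tends to a zero of $Y^2$. Each zero therefore has order exactly two, and $Y$ is a global Killing field on a cover of degree at most two. This contradicts (B). Hence $\mathcal T=0$, and $m_*=0$ a.e.
\endpf

\begin{lemma}\label{generic}
Condition {\rm(C)} holds on an open and dense set of metrics in the $C^\infty$ topology.
\end{lemma}

\pf
Consider the metrics for which (C) holds at a point where $|K|$ has a unique and nondegenerate maximizing plane. By the implicit function theorem they form an open set.

To prove density, fix a point $y$ and a maximizing plane $\sigma$, viewed as a unit $2$-form. A small change of the $2$-jet of the metric adds a small multiple of $\sigma\otimes\sigma$ to the curvature tensor at $y$. With the appropriate sign, this makes the maximum unique and nondegenerate.

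Next multiply the metric by $e^{2h}$, where near $y$ the function $h$ is a small homogeneous polynomial of degree $j+2$ in normal coordinates. This changes $\kappa$ by $H+O(|x|^{j+1})$, where $H=\mp\Delta_\sigma h$. Here $H$ can be any small homogeneous polynomial of degree $j$.

With $j=1$ we arrange that $v=\nabla\kappa(y)\ne0$. For $j\ge2$, the perturbation leaves $d\varphi_1,\dots,d\varphi_{j-1}$ unchanged at $y$, and it adds $2\,d(\p_v^{j-1}H)$ to $d\varphi_j$. This is an arbitrary small covector. Taking $j=2,\dots,n$ in turn, we make the differentials independent.
\endpf

\begin{lemma}\label{iterate}
Suppose that $|F|/2$ is admissible. Then there is a constant $\Lambda$ with the following property. For every $\bar u\in\mathcal C(I)$ and every continuous $\eta>0$ on $I$, there is a weak solution $u$ with $\p u\in C(I;L^2)$ such that, for all $t\in I$,
\[
\|u-\bar u\|_{L^1}+\|\p(u-\bar u)\|_{L^1}\le\eta(t),\qquad E(u)\le E(\bar u)+\Lambda\|P(\bar u)\|_{L^1}+\eta(t).
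\]
If $P(\bar u)=0$ outside a ball $\Omega\Subset I\times\R^d$, we may take $u=\bar u$ outside $\Omega$.
\end{lemma}

\pf
Let $I_k$ be increasing compact intervals which exhaust $I$. Start from $u_0^*=\bar u$. Given $u^*_k$, put $f_k=P(u^*_k)$. Choose an ellipsoid $\Omega^k\Subset I\times\R^d$ so large that
\[
a_k(t):=\int_{\Omega^k_t}|f_k|\ge\|f_k(t)\|_{L^1}-2^{-k}\qquad(t\in I_k).
\]
For the last assertion of the lemma take $\Omega^k=\Omega$.

Let $u^*_{k+1}$ be given by (R) on $\Omega^k$. On compact time intervals the functions $\p u^*_k(t)$ form a compact subset of $L^2$. So by \eqref{R1}, the product $\langle\p u^*_k,\p(u^*_{k+1}-u^*_k)\rangle_{L^2}$ tends to zero with the tolerance, uniformly in $t$. Hence
\[
\|f_{k+1}\|_{L^1}\le\|f_k\|_{L^1}-\tfrac12a_k+\eta_k,\qquad E(u^*_{k+1})\le E(u^*_k)+\tfrac12C_ma_k+\eta_k .
\]
Here $\eta_k\le2^{-k}$ is as small as we wish, and it can be omitted outside a compact time interval. With $\Lambda=C_m$, the quantity $E(u^*_k)+\Lambda\|f_k\|_{L^1}$ increases by at most $(1+\Lambda)\eta_k$ at each step.

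On $I_j$ we have $\|f_{k+1}\|_{L^1}\le\frac12\|f_k\|_{L^1}+2^{1-k}$ for $k\ge j$. So $f_k\to0$ at a geometric rate. By \eqref{R1}, $\p u^*_k$ is a Cauchy sequence in $C(I_j;L^2)$. The limit is a weak solution, and it satisfies the stated bounds if the $\eta_k$ are small enough.
\endpf

\noindent{\bf Proof of Theorem \ref{main}.}
Let $v$ be given by Lemma \ref{friction} with $\delta=\delta_0$. Suppose first that $v_t=0$ on some interval $(0,t)$. Then $u_1=0$, and $\|P(u_0)\|\le\delta_0(0+)=0$. In this case $u\equiv u_0$ is the desired solution.

Otherwise $E(v(t))<E_0$ for all $t>0$. At a time $t_0<\e/2$, restart Lemma \ref{friction} with a constant $\delta_1\le\delta_0(t_0)$, and denote the concatenation again by $v$. Its force is tight and has mass at most $h(t)$. Here $h=\delta_0$ on $[0,t_0]$, $h=\delta_1$ on $[2t_0,\infty)$, and $h$ is affine in between.

Apply Lemmas \ref{smooth}, \ref{zero} and \ref{iterate} on $I=(0,\infty)$, with tolerances much smaller than $h$. We obtain a weak solution $u$ with $\p u\in C(I;L^2)$ and
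\[
E(u(t))\le E(v(t))+\Lambda'h(t),
\]
where $\Lambda'$ depends only on $N$ and $d$. Choose first $t_0$ and then $\delta_1$ so that
\[
\Lambda'\delta_0(t_0)\le\e,\qquad\Lambda'\delta_1\le E_0-E(v(t_0)).
\]
This gives \eqref{enineq}.

As $t\to0$, both $u-v$ and $\p(u-v)$ tend to zero in $L^1+L^2$. Since $u$ and $v$ are bounded, $u(t)-u_0\to0$ in $L^2$. Also $\p u(t)\rightharpoonup(u_1,\nabla u_0)$ weakly in $L^2$. Because $\limsup_{t\to0}E(u(t))\le E_0$, this convergence is strong.
\endpf

\noindent{\bf Proof of Theorem \ref{main2}.}
The map $v$ belongs to $\mathcal C(\R)$, and $P(v)=0$ outside $\Omega$. Apply Lemmas \ref{zero} and \ref{iterate} with $\bar u=v$ and $\eta=1/k$.
\endpf

\begin{thebibliography}{99}

\bibitem{A} D.~V.~Anosov, Geodesic flows on closed Riemannian manifolds of negative curvature, {\it Proc. Steklov Inst. Math.}, {\bf 90} (1967).

\bibitem{BGO} L.~Boccardo, T.~Gallou\"et and L.~Orsina, Existence and uniqueness of entropy solutions for nonlinear elliptic equations with measure data, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, {\bf 13} (1996), 539--551.

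\bibitem{BZ} A.~Bressan and Y.~Zheng, Conservative solutions to a nonlinear variational wave equation, {\it Comm. Math. Phys.}, {\bf 266} (2006), 471--497.

\bibitem{CST} T.~Cazenave, J.~Shatah and A.~S.~Tahvildar-Zadeh, Harmonic maps of the hyperbolic space and development of singularities in wave maps and Yang--Mills fields, {\it Ann. Inst. H. Poincar\'e Phys. Th\'eor.}, {\bf 68} (1998), 315--349.

\bibitem{CHL} G.~Chen, T.~Huang and C.~Liu, Finite time singularities for hyperbolic systems, arXiv:1311.5196.

\bibitem{CM} D.~Cioranescu and F.~Murat, A strange term coming from nowhere, in {\it Topics in the Mathematical Modelling of Composite Materials}, Birkh\"auser, Boston, 1997, 45--93.

\bibitem{DS} C.~De Lellis and L.~Sz\'ekelyhidi Jr., The Euler equations as a differential inclusion, {\it Ann. of Math.}, {\bf 170} (2009), 1417--1436.

\bibitem{F} A.~Freire, Global weak solutions of the wave map system to compact homogeneous spaces, {\it Manuscripta Math.}, {\bf 91} (1996), 525--533.

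\bibitem{FMS} A.~Freire, S.~M\"uller and M.~Struwe, Weak convergence of wave maps from $(1+2)$-dimensional Minkowski space to Riemannian manifolds, {\it Invent. Math.}, {\bf 130} (1997), 589--617.

\bibitem{GW} Z.~Geng and C.~Wang, On variational approximations for wave maps, arXiv:2605.17536.

\bibitem{GHZ} R.~Glassey, J.~Hunter and Y.~Zheng, Singularities of a variational wave equation, {\it J. Differential Equations}, {\bf 129} (1996), 49--78.

\bibitem{LM} A.~D.~Lewis and R.~M.~Murray, Configuration controllability of simple mechanical control systems, {\it SIAM J. Control Optim.}, {\bf 35} (1997), 766--790.

\bibitem{MS} S.~M\"uller and M.~Struwe, Global existence of wave maps in $1+2$ dimensions with finite energy data, {\it Topol. Methods Nonlinear Anal.}, {\bf 7} (1996), 245--259.

\bibitem{MSv} S.~M\"uller and V.~\v Sver\'ak, Convex integration for Lipschitz mappings and counterexamples to regularity, {\it Ann. of Math.}, {\bf 157} (2003), 715--742.

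\bibitem{QZ} P.~Qu and M.~Zhang, Sharp non-uniqueness of weak solutions to the semilinear wave equation, arXiv:2609.15442.

\bibitem{R} T.~Rivi\`ere, Everywhere discontinuous harmonic maps into spheres, {\it Acta Math.}, {\bf 175} (1995), 197--226.

\bibitem{S} J.~Shatah, Weak solutions and development of singularities of the $SU(2)$ $\sigma$-model, {\it Comm. Pure Appl. Math.}, {\bf 41} (1988), 459--469.

\bibitem{We} M.~I.~Weinstein, Nonlinear Schr\"odinger equations and sharp interpolation estimates, {\it Comm. Math. Phys.}, {\bf 87} (1983), 567--576.

\bibitem{W} E.~Wiedemann, Existence of weak solutions for the incompressible Euler equations, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, {\bf 28} (2011), 727--730.

\end{thebibliography}
\end{document}
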